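# Unitary ensembles with continuous potentials have sine-kernel limits almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a unitary random matrix ensemble with weight $e^{-nV}$, the universality conjecture predicts sine-kernel statistics where the equilibrium density is positive. We prove this at almost every such point for every continuous confining potential $V$. At almost every such point, the convergence of the kernel is locally uniform exactly when $V$ is differentiable there.

We also give a criterion at prescribed points. For locally Lipschitz $V$, it yields the sine kernel wherever the equilibrium measure has a finite positive derivative. For convex $V\in C^{1,\alpha}_{\rm loc}$ with $\alpha>\frac12$, it yields the Airy kernel and the Tracy–Widom law. The exponent $\frac12$ is sharp for the Airy limit.

## 1 Introduction

We study the ensembles whose eigenvalues have joint density proportional to
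$$\prod_{i<j}(x_i-x_j)^2\prod_{j=1}^n e^{-nV(x_j)}.$$
Throughout, the potential satisfies

▹ $V:\mathbb R\to\mathbb R$ is continuous;

▹ $V(x)/\log|x|\to\infty$ as $|x|\to\infty$.

The eigenvalues form a determinantal process with kernel
$$K_n(x,y):=e^{-n(V(x)+V(y))/2}\sum_{j=0}^{n-1}p_j(x)p_j(y),$$
where the $p_j$ are the orthonormal polynomials for $e^{-nV}dx$. Their limiting distribution is the *equilibrium measure* $\mu$, the unique probability measure minimising
$$-\iint\log|x-y|\,d\mu(x)\,d\mu(y)+\int V\,d\mu. \tag{1.1}$$
We write $\rho$ for the density of the absolutely continuous part of $\mu$.

The bulk universality conjecture says that, irrespective of $V$, at points with $\rho(x)>0$ one has
$$\frac1nK_n\Big(x+\frac un,x+\frac vn\Big)\to S_{\rho(x)}(u,v),\qquad S_s(u,v):=\frac{\sin\pi s(u-v)}{\pi(u-v)}. \tag{1.2}$$
See [18] for the conjecture and [15] for a survey.

Pastur and Shcherbina [18] proved (1.2) for sufficiently smooth potentials. Riemann–Hilbert methods cover real analytic $V$ [4] and a class of potentials with Lipschitz second derivative [17]. The weakest hypotheses known to us are those of Levin and Lubinsky [12], who build on Totik [22] and require $V'$ and $\rho$ to be continuous near $x$. This leaves the conjecture open already for Lipschitz potentials.

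At a soft edge, the Airy kernel has been obtained in the settings of [4, 17] and for $C^4$ potentials [2]. For more general weights, [13] reduces the question to the behaviour of the kernel on the diagonal.

More is known when the measure of orthogonality does not depend on $n$. Eichinger, Lukić and Simanek [6] proved universality almost everywhere on the absolutely continuous part of any determinate measure, and [7] gives necessary and sufficient conditions. These results need the measure to be locally flat in terms of its Weyl coefficient. They do not apply to $e^{-nV}dx$, which varies exponentially on scales larger than $1/n$.

In this paper we prove the conjecture, in its almost everywhere form, for all continuous potentials. In outline, our proof resembles the scheme that Langer, Pruckner and Woracek [10] use for canonical systems, itself a weighted form of Kasahara's rescaling [9]. One zooms in with a weight that keeps the rescaled family compact, and then shows that every limit point is a model object. Here the rescaled objects are spaces of weighted polynomials. In the bulk the model is a Paley–Wiener space, which is the de Branges space of a constant Hamiltonian. In [10] the ambient space is compact; in our setting compactness has to be proved.

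Section 2 contains preliminaries. In Section 3 we enclose the limit points of the rescaled spaces by means of comparison measures, which are constructed in Section 4. The main theorem is proved in Section 5, and Section 6 treats prescribed points.

We write $\langle z\rangle:=2+|z|$. The notation $f\lesssim g$ means $f\le Cg$ with $C$ independent of $n$ and of the variables. Estimates involving $n$ are only required for large $n$.

### Formulation of the main theorem

**1.1 Theorem.** *For Lebesgue almost every $x$ with $\rho(x)>0$ the following statements hold.*

(i) *The limit (1.2) holds in $L^2_{\rm loc}(\mathbb R^2)$, and also at $u=v=0$.*

(ii) *For each $m$, the $m$-point correlation function of the points $n(x_j-x)$ converges in $L^1_{\rm loc}(\mathbb R^m)$ to $\det[S_{\rho(x)}(u_i,u_j)]$. These points converge in distribution to the sine process of intensity $\rho(x)$.*

The measure $\mu$ may have a singular part, and its support may have empty interior. We make no claim about statistics on the singular part. Smoothness of $V$ affects only the mode of convergence.

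**1.2 Addition to Theorem 1.1.** *For almost every $x$ with $\rho(x)>0$, the limit (1.2) is locally uniform if and only if $V$ is differentiable at $x$.*

### A variant for prescribed points

Let $K_{\rm Ai}(u,v):=\int_0^\infty {\rm Ai}(u+t){\rm Ai}(v+t)\,dt$.

**1.3 Theorem.** *Assume that $\mu$ is absolutely continuous. Let $x_n\in\mathbb R$ and $r_n>0$, and set $\rho_n(u):=nr_n\rho(x_n+r_nu)$. Suppose that*

(a) $\sup_n\int\rho_n(u)^2\langle u\rangle^{-5/2}du<\infty$;

(b) *$\rho_n\,du$ converges vaguely either to $s\,du$ with $s>0$, or to $\pi^{-1}\sqrt{\max(-u,0)}\,du$;*

(c) *there are real affine functions $\ell_n$ such that $nV(x_n+r_nu)-2\ell_n(u)\to0$ locally uniformly.*

*Then $r_nK_n(x_n+r_nu,x_n+r_nv)$ converges locally uniformly to $S_s$ in the first case and to $K_{\rm Ai}$ in the second.*

**1.4 Corollary.** *Let $V$ be locally Lipschitz. Then $\mu$ is absolutely continuous, and (1.2) holds locally uniformly at every $x$ where the distribution function of $\mu$ has a finite positive derivative $\rho(x)$.*

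**1.5 Corollary.** *Let $V$ be convex, with $V'$ locally Hölder continuous of exponent $\alpha>\frac12$, and set $b:=\max\operatorname{supp}\mu$. Then $\rho(b-t)\sim\gamma\sqrt t$ as $t\downarrow0$ for some $\gamma>0$. With $r_n:=(\pi\gamma n)^{-2/3}$,*
$$r_nK_n(b+r_nu,b+r_nv)\to K_{\rm Ai}(u,v) \tag{1.3}$$
*locally uniformly, and $(\max_jx_j-b)/r_n$ converges in distribution to the Tracy–Widom law.*

Example 6.1 shows that (1.3) can fail for $\alpha=\frac12$.

Several ingredients of the proofs have well-known precedents.

▹ Normal families of rescaled kernels are due to Lubinsky [14]; see also [12].

▹ Two-sided estimates for Christoffel functions and the discretisation of potentials go back to [16, 22] and the work cited there. A counterpart of Theorem 1.1 for $C^{1,1}$ weights on complex manifolds is due to Berman [1].

▹ Constrained energy problems were introduced in [19, 5].

▹ The last step of Proposition 3.3 is an argument of a type familiar from de Branges' theory [3].

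## 2 Preliminaries

### Logarithmic potentials

Unless stated otherwise, measures are finite, positive and compactly supported in $\mathbb R$. We write $|\lambda|$ for the mass of $\lambda$ and $\lambda'$ for the density of its absolutely continuous part. Set
$$h_\lambda(z):=\int\log|z-t|\,d\lambda(t),\qquad C_\lambda(z):=\int\frac{d\lambda(t)}{z-t}.$$
The function $h_\lambda$ is subharmonic, and it is continuous if $\lambda$ has a density in $L^2$. With $\chi(t):=\frac12\log(1+t^{-2})$, whose integral is $\pi$, we have
$$h_\lambda(x+iy)-h_\lambda(x)=\int\chi\Big(\frac{x-t}{y}\Big)d\lambda(t). \tag{2.1}$$
This quantity is nonnegative and increases with $|y|$. It is at most $\pi L|y|$ if $\lambda\le L\,dx$.

By [20, Theorems I.1.3, I.4.8, I.5.1], $\mu$ has compact support, $h_\mu$ is continuous on $\mathbb C$, and $V-2h_\mu$ attains its minimum over $\mathbb R$ at every point of $\operatorname{supp}\mu$. Adding a constant to $V$ does not change $K_n$, so we assume
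$$2h_\mu\le V\ \text{ on }\mathbb R,\qquad 2h_\mu=V\ \text{ on }\operatorname{supp}\mu. \tag{2.2}$$

**2.1 Lemma.** *Let $\lambda\ne0$ have a continuous potential. Let $\Psi$ be subharmonic on $\mathbb C$ with $\Psi(z)\le|\lambda|\log|z|+O(1)$ at infinity. If $\Psi\le h_\lambda+c$ on $\operatorname{supp}\lambda$, then the same holds on $\mathbb C$.*

*Proof.* The function $\Psi-h_\lambda$ is upper semicontinuous, subharmonic off $\operatorname{supp}\lambda$, and bounded above near infinity. Apply the maximum principle. ∎

**2.2 Lemma.** *Let $\kappa$ have a bounded density, let $0<m<|\kappa|$, and let $Q$ be continuous. Among the measures $\omega\le\kappa$ of mass $m$ there is one minimising $-\int h_\omega\,d\omega+2\int Q\,d\omega$. For this measure and some $c\in\mathbb R$,*
$$Q\le h_\omega+c\ \text{ on }\operatorname{supp}\omega,\qquad Q\ge h_\omega+c\ \text{ on }\operatorname{supp}(\kappa-\omega).$$

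*Proof.* The admissible densities form a weakly compact subset of $L^2$, on which the functional is weakly continuous. So a minimiser exists.

Suppose that the continuous function $Q-h_\omega$ is larger at some $t_1\in\operatorname{supp}\omega$ than at some $t_2\in\operatorname{supp}(\kappa-\omega)$. Remove a small multiple of $\omega$ near $t_1$, and add the same mass as a multiple of $\kappa-\omega$ near $t_2$. This lowers the functional to first order, a contradiction. ∎

**2.3 Lemma.** *Let $\lambda$ be a measure. For almost every $x$, the measures $n\lambda(x+du/n)$ converge vaguely to $\lambda'(x)\,du$, and there is $a\in\mathbb R$ such that*
$$\psi_n(z):=n\big(h_\lambda(x+z/n)-h_\lambda(x)\big)-a\operatorname{Re}z$$
*has the following properties:*

(i) *$\psi_n\to\pi\lambda'(x)|\operatorname{Im}z|$ locally uniformly on $\mathbb C\setminus\mathbb R$;*

(ii) *$e^{\beta|\psi_n|}\to1$ in $L^1_{\rm loc}(\mathbb R)$ for every $\beta>0$.*

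We call such points *typical* for $\lambda$.

*Proof.* Almost every $x$ is a Lebesgue point of $\lambda$ at which $C_\lambda$ has a finite nontangential limit $a-i\pi\lambda'(x)$ from above. Since $h_\lambda$ is the real part of a primitive of $C_\lambda$, integration along rays gives (i).

Put $\varepsilon_n:=n\lambda(x+du/n)-\lambda'(x)\,du$. The total variation of $\varepsilon_n$ on $[-R,R]$ is $\lesssim R$ uniformly, and it tends to $0$ for fixed $R$. By (i) and (2.1), for $u$ in a bounded interval $I$,
$$\psi_n(u)=o(1)-\int\chi(u-t)\,d\varepsilon_n(t).$$
For large $R$, the part $|t|>R$ contributes $O(1/R)$. Let $m_n\to0$ be the total variation of $\varepsilon_n$ on $[-R,R]$. Jensen's inequality gives
$$\int_I\exp\Big(\beta\int_{|t|\le R}\chi(u-t)\,d|\varepsilon_n|(t)\Big)du\le\sup_t\int_Ie^{\beta m_n\chi(u-t)}du\to|I|.$$
Letting $R\to\infty$ proves (ii). ∎

### A weighted rescaling transformation

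Let points $x_n$, scales $r_n>0$ and real affine functions $\ell_n$ be given. Define
$$W_n(u):=nV(x_n+r_nu)-2\ell_n(u),$$
$$\mathcal P_n:=\{e^{-\ell_n}p:\ p\text{ a polynomial of degree}<n\},\qquad\|f\|_n^2:=\int|f|^2e^{-W_n}du.$$
Let $\Pi_n$ be the orthogonal projection of $L^2(\mathbb R)$ onto $\mathcal E_n:=e^{-W_n/2}\mathcal P_n$. Its kernel is
$$r_nK_n(x_n+r_nu,x_n+r_nv)=k_n(u,v)\,e^{-(W_n(u)+W_n(v))/2}. \tag{2.3}$$
Here $k_n(z,w)=\sum_jf_j(z)f_j(w)$ for a real orthonormal basis $(f_j)$ of $\mathcal P_n$, so $k_n$ is entire.

A pair $(\lambda,c)$, consisting of a measure and a real number, is rescaled by
$$\lambda_n(B):=n\lambda(x_n+r_nB),\qquad\varphi_n(z):=n\big(h_\lambda(x_n+r_nz)+c\big)-\operatorname{Re}\ell_n(z).$$
Thus $\varphi_n+\operatorname{Re}\ell_n$ differs from $h_{\lambda_n}$ by a constant.

### The limit spaces

We use two kinds of *model potentials* $\varphi$. Each comes with its Riesz measure $\nu=\frac1{2\pi}\Delta\varphi$ and a closed subspace $\mathcal H(\varphi)$ of $L^2(\mathbb R)$.

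▹ For $\varphi=\pi s|\operatorname{Im}z|$ with $s\ge0$, we have $\nu=s\,du$. The space $\mathcal H(\varphi)$ is the Paley–Wiener space $PW_{\pi s}$, with kernel $S_s$.

▹ For $\varphi=-\frac23\operatorname{Re}z^{3/2}$ (principal branch), we have $\nu=\pi^{-1}\sqrt{\max(-u,0)}\,du$. The space is $\mathcal H(\varphi):=\mathcal AL^2(0,\infty)$, with kernel $K_{\rm Ai}$. Here $\mathcal Ag(u):=\int{\rm Ai}(u+t)g(t)\,dt$ is a self-adjoint unitary operator on $L^2(\mathbb R)$.

**2.4 Lemma.** *Let $\varphi$ be a model potential.*

(i) *If $f$ is entire, $f\in L^2(\mathbb R)$, and $|f|\lesssim\langle z\rangle^Ne^\varphi$ for some $N$, then $f\in\mathcal H(\varphi)$.*

(ii) *The entire functions $f\in\mathcal H(\varphi)$ with $|f|\le C_N\langle z\rangle^{-N}e^\varphi$ for every $N$ are dense in $\mathcal H(\varphi)$.*

*Proof.* In the first case this is the Paley–Wiener theorem.

In the second case, $|{\rm Ai}|\lesssim e^\varphi$ on $\mathbb C$, and $\varphi(z+t)$ is nonincreasing in $t\in\mathbb R$. Every solution $Y$ of Airy's equation satisfies $zY(z+t)=(\partial_t^2-t)Y(z+t)$. Repeated integration by parts shows that $\mathcal Ag$ has the decay in (ii) when $g\in C_c^\infty(0,\infty)$.

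For (i), let $\zeta:=e^{2\pi i/3}$ and $g\in C_c^\infty(-\infty,0)$. Then
$$\mathcal Ag=-\bar\zeta T_+-\zeta T_-,\qquad T_\pm(z):=\int{\rm Ai}\big(\zeta^{\mp1}(z+t)\big)g(t)\,dt.$$
For $\pm\operatorname{Im}z\ge0$ we have $\varphi(\zeta^{\mp1}z)=-\varphi(z)$. The same integration by parts gives $|T_\pm|\le C_M\langle z\rangle^{-M}e^{-\varphi}$ in these half-planes, for every $M$. By Cauchy's theorem, $\int_{\mathbb R}fT_\pm=0$. Hence $\mathcal Af$ vanishes on $(-\infty,0)$. ∎

## 3 Bounds for the limit points

In this section we fix a rescaling and a pair $(\lambda,c)$. Except in Lemma 3.1, we assume
$$e^{-W_n/2}\to1\quad\text{in }L^2_{\rm loc}(\mathbb R). \tag{3.1}$$

We begin with the estimate that provides compactness.

**3.1 Lemma.** *Assume that $|\lambda|=1$ and that the $\lambda_n$ have densities satisfying condition* (a) *of Theorem 1.3. Suppose that $W_n\le2\varphi_n$ on $\operatorname{supp}\lambda_n$, and that $W_n\le2\varphi_n+C_0$ on a subset of $[-1,1]$ of measure at least $1$. Then there is $N$ such that*
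$$|f(z)|\lesssim\langle z\rangle^Ne^{\varphi_n(z)}\|f\|_n,\qquad f\in\mathcal P_n,\ z\in\mathbb C.$$

*Proof.* Let $\|f\|_n=1$, and set
$$F:=\log|f|-\varphi_n,\qquad X:=\{u\in\operatorname{supp}\lambda_n:F(u)>4\log\langle u\rangle\}.$$
Then $\int_X\langle u\rangle^8du\le1$. Let $\tau:=\lambda_n|_X$. By (a) and two applications of the Cauchy–Schwarz inequality, every measurable $g$ satisfies
$$\int|g|\,d\tau\lesssim\Big(\int_X|g|^2\langle t\rangle^{5/2}dt\Big)^{1/2}\le\Big(\int|g|^4\langle t\rangle^{-3}dt\Big)^{1/4}.$$
Taking $g=1$ and $g=\log|z-\cdot|$ gives
$$|\tau|\le C_1,\qquad|h_\tau(z)|\le C_1\log\langle z\rangle,$$
with $C_1$ independent of $n$ and $f$.

By Chebyshev's inequality, $F\lesssim1$ on a set $B\subseteq[-1,1]$ of measure at least $\frac12$. Let $\beta$ be normalised Lebesgue measure on $B$. Then $|h_\beta-\log\langle z\rangle|\lesssim1$. Put $M:=C_1+4$ and
$$v:=\varphi_n-h_\tau+Mh_\beta.$$
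Up to a constant, $v+\operatorname{Re}\ell_n$ is the potential of $\lambda_n-\tau+M\beta$. This measure is positive, has mass at least $n$, and has a density in $L^2$. It is carried by $(\operatorname{supp}\lambda_n\setminus X)\cup B$.

On that set $\log|f|\le v+C$, and by continuity the same holds on the support of the measure. Since $fe^{\ell_n}$ is a polynomial of degree less than $n$, Lemma 2.1 gives $\log|f|\le v+C$ on $\mathbb C$. The assertion follows with $N=M+C_1$. ∎

**3.2 Proposition.** *Assume that $|\lambda|=1$, that the $\lambda_n$ have densities satisfying* (a)*, and that $W_n\le2\varphi_n$ on $\operatorname{supp}\lambda_n$. Suppose that $\varphi_n$ converges locally uniformly on $\mathbb C$ to a model potential $\varphi$. Then $(k_n)$ is locally bounded on $\mathbb C^2$. Moreover, every weak limit point of a bounded sequence $g_n\in\mathcal E_n$ belongs to $\mathcal H(\varphi)$.*

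*Proof.* By (3.1), $W_n\to0$ locally in measure, so Lemma 3.1 applies. It bounds $k_n(z,\bar z)$, and hence $k_n(z,w)$, on compact sets.

Write $g_n=e^{-W_n/2}f_n$. The $f_n$ form a normal family, and each limit $f$ satisfies $|f|\lesssim\langle z\rangle^Ne^\varphi$. Along the corresponding subsequence, $g_n\to f$ in $L^2_{\rm loc}$. So every weak limit point is such an $f$, and Lemma 2.4 (i) applies. ∎

For the opposite inclusion we use the exponential integrability of the Hilbert transform of a bounded function; see [8, Chapters III and VI]. It provides an absolute constant $\theta\in(0,1)$ with the following property. For every interval $I$ of length $1$ and every measurable $e$ with $|e|\le\frac12$,
$$\int_I\exp\Big(2\theta\Big|{\rm p.v.}\!\int_{3I}\frac{e(t)}{u-t}\,dt\Big|\Big)du\lesssim1. \tag{3.2}$$
We fix this $\theta$ from now on.

**3.3 Proposition.** *Let $\varphi$ be a model potential with $\nu\ne0$. Assume that $|\lambda|\le1$, that $\lambda$ has no atoms, that $\lambda_n\to\nu$ vaguely, and that $\varphi_n\to\varphi$ locally uniformly on $\mathbb C\setminus\mathbb R$. Suppose also that*
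$$\theta\varphi_n(u)+(1-\theta)\varphi_n\big(u+i\langle u\rangle^{-3}\big)\le\tfrac12W_n(u)+C,\qquad u\in\mathbb R. \tag{3.3}$$
*Then $\Pi_nf\to f$ for every $f\in\mathcal H(\varphi)$.*

*Proof.* It suffices to show that every subsequence has a further subsequence with this property. We may therefore pass to subsequences.

① *Discretisation.* Let $\Lambda_n$ be the distribution function of $\lambda_n$ with $\Lambda_n(0)=0$. Whenever $j\in\mathbb Z$ and $j+\frac12$ is interior to the range of $\Lambda_n$, choose $t_{n,j}$ with $\Lambda_n(t_{n,j})=j+\frac12$. There are at most $n$ such points. Their counting function, normalised to vanish at $0$, equals $\Lambda_n+e_n$ with $|e_n|\le\frac12$. Set
$$A_n(z):=d_ne^{-\ell_n(z)}\prod_j(z-t_{n,j}),\qquad\Phi_n:=\log|A_n|-\varphi_n,$$
where $d_n>0$ is chosen so that $\Phi_n(i)=0$. Integration by parts gives, for nonreal $z$,
$$\Phi_n(z)=\operatorname{Re}\int\Big(\frac1{z-t}-\frac1{i-t}\Big)e_n(t)\,dt.$$
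Therefore
$$|\Phi_n(z)|\lesssim\log\langle z\rangle+\log^+\frac1{|\operatorname{Im}z|}. \tag{3.4}$$
For almost every $u$ in a unit interval $I$, the same formula shows that $\Phi_n(u)$ differs by $O(\log\langle u\rangle)$ from the principal value in (3.2) with $e=e_n$.

② *The norm estimate.* The zeros of $A_n$ are real, so $|A_n(u+iy)|$ increases with $|y|$. By (3.3) and (3.4),
$$\begin{aligned}\log|A_n(u)|&\le\theta\log|A_n(u)|+(1-\theta)\log\big|A_n(u+i\langle u\rangle^{-3})\big|\\&\le\tfrac12W_n(u)+\theta\Phi_n(u)+C\log\langle u\rangle.\end{aligned}$$
Now (3.2) yields an integer $M\ge1$ such that
$$\int|A_n|^2e^{-W_n}\langle u\rangle^{-M}du\lesssim1. \tag{3.5}$$

③ *Passage to the limit.* By (3.4) and monotonicity in $|y|$, the $A_n$ form a normal family. Assume $A_n\to A$. Then $\log|A|-\varphi$ obeys the bound (3.4), and $\int|A|^2\langle u\rangle^{-M}du<\infty$ by (3.1) and (3.5).

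Let $t_j$ be the points where the distribution function of $\nu$, normalised at $0$, equals $j+\frac12$. There are infinitely many. For these indices $t_{n,j}\to t_j$, while all other $t_{n,j}$ leave every compact set. By Hurwitz's theorem, the zeros of $A$ are exactly the $t_j$, and they are simple.

Choose a set $J$ of $M$ such indices, and put
$$A_0(z):=\frac{A(z)}{\prod_{j\in J}(z-t_j)},\qquad g_j(z):=\frac{A_0(z)}{z-t_j}\quad(j\notin J).$$
These functions are entire and lie in $L^2(\mathbb R)$. The corresponding quotients $g_{n,j}$ of $A_n$ belong to $\mathcal P_n$ and converge to $g_j$ locally uniformly. Using (3.1) on bounded sets and (3.5) for the tails, we get $e^{-W_n/2}g_{n,j}\to g_j$ in $L^2(\mathbb R)$. Hence $\Pi_nf\to f$ on the closed span of the $g_j$.

④ *The span contains $\mathcal H(\varphi)$.* Let $g\in L^2(\mathbb R)$ satisfy $\int gg_j=0$ for all $j\notin J$. Let $f$ be as in Lemma 2.4 (ii). Consider
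$$D(z):=\frac1{A_0(z)}\int g(t)\,\frac{f(t)A_0(z)-A_0(t)f(z)}{t-z}\,dt.$$
The integral is entire and vanishes at the zeros of $A_0$, so $D$ is entire. For nonreal $z$,
$$D(z)=\int\frac{g(t)f(t)}{t-z}\,dt-\frac{f(z)}{A_0(z)}\int\frac{g(t)A_0(t)}{t-z}\,dt. \tag{3.6}$$
The decay of $f$ and the lower bound for $|A|$ give
$$|f(z)/A_0(z)|\lesssim\langle z\rangle^{-1}\big(1+|\operatorname{Im}z|^{-C}\big).$$
Hence $|D(z)|\lesssim|\operatorname{Im}z|^{-1}+|\operatorname{Im}z|^{-C-1}$. Averaging the subharmonic function $\log|D|$ over unit discs shows that $D$ is bounded. It tends to zero along the imaginary axis, so $D=0$.

Multiply (3.6) by $z=iy$ and let $y\to\infty$. We obtain $\int gf=0$. By Lemma 2.4 (ii), the closed span of the $g_j$ contains $\mathcal H(\varphi)$. ∎

The two inclusions together determine the kernel.

**3.4 Lemma.** *If the conclusions of Propositions 3.2 and 3.3 hold with the same $\varphi$, then $k_n$ converges locally uniformly on $\mathbb C^2$ to the kernel of $\mathcal H(\varphi)$.*

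*Proof.* If $g\perp\mathcal H(\varphi)$, then $\|\Pi_ng\|^2=(\Pi_ng,g)\to0$, because all weak limit points of $\Pi_ng$ lie in $\mathcal H(\varphi)$. Thus $\Pi_n$ converges strongly to the projection $\Pi$ onto $\mathcal H(\varphi)$.

Test (2.3) against compactly supported continuous functions and use (3.1). This shows that every limit point of the normal family $(k_n)$ is the kernel of $\Pi$. ∎

## 4 Construction of comparison measures

For a general continuous potential, $\mu$ need not satisfy the hypotheses of Section 3. We construct substitutes that do. The *contact set* of a pair $(\lambda,c)$ is
$$\{x\in\mathbb R:h_\lambda(x)+c=V(x)/2\}.$$
We may assume $\int\rho>0$. Fix a compact interval $I$ containing $\operatorname{supp}\mu$ in its interior.

**4.1 Proposition.** *There is a countable family of pairs $(\lambda,c)$ with the following properties.*

(i) *Each $\lambda$ is a probability measure with bounded density, and $V/2\le h_\lambda+c$ on $\operatorname{supp}\lambda$.*

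(ii) *For almost every $x$ with $\rho(x)>0$ and every $\eta>0$, some pair has $x$ in its contact set and satisfies $\lambda'(x)\le\rho(x)+\eta$.*

*Proof.* For large integers $L$, apply Lemma 2.2 with $\kappa=L\mathbf 1_I\,dx$, $m=1$ and $Q=V/2$. The resulting pairs $(\omega_L,c_L)$ satisfy (i).

On $\operatorname{supp}\omega_L$ we have $h_\mu\le V/2\le h_{\omega_L}+c_L$. By Lemma 2.1, $h_\mu\le h_{\omega_L}+c_L$ everywhere. Combining this with (2.2) and the second inequality of Lemma 2.2, we see that the contact set contains almost every $x\in\operatorname{supp}\mu$ with $\omega_L'(x)<L$.

Mollifications of $\mu$ have bounded densities. Their energies (1.1) tend to that of $\mu$, since $h_\mu$ and $V$ are continuous. Thus $(\omega_L)$ is a minimising sequence for (1.1). Lower semicontinuity and uniqueness of the minimiser imply $\omega_L\to\mu$ weakly. For compact $B$, Fatou's lemma gives
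$$\int_B\liminf_{L\to\infty}\omega_L'\,dx\le\limsup_{L\to\infty}\omega_L(B)\le\mu(B).$$
Consequently $\liminf_L\omega_L'\le\rho$ almost everywhere, which proves (ii). ∎

The second construction must deal with the singular and highly concentrated parts of $\mu$, where discretisation can be inaccurate. We put additional mass there and take it from the part with bounded density.

**4.2 Proposition.** *There is a countable family of pairs $(\lambda,c)$ with the following properties.*

(i) *Each $\lambda$ has no atoms and has mass at most $1$. For constants $C,y_0>0$ depending on the pair,*
$$\theta h_\lambda(x)+(1-\theta)h_\lambda(x+iy)+c\le\tfrac12V(x)+Cy,\qquad x\in\mathbb R,\ 0<y\le y_0. \tag{4.1}$$

(ii) *For almost every $x$ with $\rho(x)>0$ and every $\eta\in(0,\rho(x))$, some pair has $x$ in its contact set and satisfies $\lambda'(x)\ge\rho(x)-\eta$.*

*Proof.* Put $q:=\theta^{-1}-1$. We construct one pair for each sufficiently small rational $\delta>0$.

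① *Splitting $\mu$.* Write $\mu=\mu_1+\mu_2+\sigma$, where $\mu_1:=\min(\rho,L)\,dx$ and $\mu_2$ is the restriction of $\mu$ to a compact Lebesgue null set $Z\subseteq\operatorname{supp}\mu$. Choose $L\ge1/\delta$ and $Z$ so that $|\sigma|\le\delta$. The three potentials are upper semicontinuous and have a continuous sum, so each is continuous. In particular, none of the three measures has atoms.

Define
$$\Psi_1(z):=\sup_{w\in\mathbb C}\big(h_\sigma(z+w)-|w|\big).$$
This function is Lipschitz and subharmonic, and it is at most $|\sigma|\log|z|+O(1)$ at infinity.

Suppose that $|C_\sigma|\le\frac12$ in the cone $\{x+w:|\operatorname{Re}w|\le\operatorname{Im}w,\ w\ne0\}$. Then, for all $w$,
$$h_\sigma(x+w)\le h_\sigma(x+\operatorname{Re}w+i|w|)\le h_\sigma(x)+|w|,$$
and so $\Psi_1(x)=h_\sigma(x)$. The nontangential maximal function of the Cauchy transform is of weak type $(1,1)$ on measures. Hence, with an absolute constant $C_2$,
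$$|\{x\in\mathbb R:\Psi_1(x)\ne h_\sigma(x)\}|\le C_2\delta. \tag{4.2}$$

Next, cover $Z$ by a finite union $O$ of open intervals with $|O|\le\delta$, whose closures are disjoint and interior to $I$. Let $G$ be the Green function of $\mathbb C\setminus(I\setminus O)$ with pole at infinity, extended by zero. It is continuous, nonnegative and subharmonic, and it equals $\log|z|+O(1)$ at infinity. It vanishes on $I\setminus O$ and is positive on $O$.

② *Moving the mass.* Set
$$\Psi:=q\Psi_1+\delta G,\qquad m:=q|\sigma|+\delta\le\delta/\theta.$$
For small $\delta$ we have $m<|\mu_1|$. Apply Lemma 2.2 with $\kappa=\mu_1$ and $Q=\Psi$, and then Lemma 2.1. We obtain $\omega\le\mu_1$ of mass $m$ and $c\in\mathbb R$ such that
$$h_\omega-c\ge\Psi\ \text{ on }\mathbb C,\qquad h_\omega-c=\Psi\ \text{ on }\operatorname{supp}(\mu_1-\omega). \tag{4.3}$$
Define
$$\lambda:=\mu-\omega+q\sigma=(\mu_1-\omega)+\mu_2+\theta^{-1}\sigma.$$
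This is a positive measure without atoms, of mass $1-\delta$.

③ *Proof of (4.1).* Put $R(x,y):=h_{\mu_2}(x+iy)-h_{\mu_2}(x)\ge0$. By (2.1), the left side of (4.1) is at most
$$h_\mu(x)-\big(h_\omega(x)-c\big)+qh_\sigma(x+iy)+\pi Ly+R(x,y).$$
We have $h_\sigma(x+iy)\le\Psi_1(x)+y$. So (2.2) and (4.3) bound this expression by
$$\tfrac12V(x)-\delta G(x)+(q+\pi L)y+R(x,y).$$
Take a compact neighbourhood $Z'\subseteq O$ of $Z$. On $Z'$, uniform continuity gives $R(x,y)\le\delta\min_{Z'}G$ for small $y$. Outside $Z'$, (2.1) gives $R(x,y)\le Cy^2$. This proves (4.1).

④ *The contact set.* Let $\eta>0$. By (4.2), the set
$$O\cup\{\rho>L\}\cup\{\Psi_1\ne h_\sigma\}\cup\{\omega'>\eta\}$$
has measure at most $\big(2+C_2+(\theta\eta)^{-1}\big)\delta$. For almost every $x$ outside it with $\rho(x)>\eta$, we have
$$\lambda'(x)\ge(\mu_1-\omega)'(x)\ge\rho(x)-\eta>0$$
and $x\in\operatorname{supp}(\mu_1-\omega)$. At such a point, (4.3) gives $h_\omega(x)-c=qh_\sigma(x)$. Hence $h_\lambda(x)+c=h_\mu(x)=V(x)/2$.

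Letting $\delta\to0$ for each rational $\eta$ proves (ii). ∎

## 5 Proof of Theorem 1.1 and its addition

Almost every $x$ with $\rho(x)>0$ has all of the following properties:

▹ statement (ii) of Propositions 4.1 and 4.2 holds at $x$;

▹ $x$ is typical for $\mu$ and for every measure in the two families;

▹ $x$ belongs to $\operatorname{supp}\mu$, and it is a density point of $\operatorname{supp}\mu$ and of every contact set from the two families that contains it.

Fix such a point. Let $a$ and $\psi_n$ be as in Lemma 2.3 for $\mu$. We rescale with
$$x_n:=x,\qquad r_n:=1/n,\qquad\ell_n(z):=\tfrac n2V(x)+az.$$

① *The weight.* By (2.2), $W_n\ge2\psi_n$ on $\mathbb R$, with equality on the rescaled support of $\mu$. Since $x$ is a density point of the support, Lemma 2.3 (ii) shows that $W_n\to0$ locally in measure. It also shows that the functions $e^{-W_n}\le e^{2|\psi_n|}$ are locally uniformly integrable. Thus (3.1) holds.

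② *The comparison potentials.* Let $(\lambda,c)$ belong to one of the families, with $x$ in its contact set. Let $\tilde a$ and $\tilde\psi_n$ be as in Lemma 2.3 for $\lambda$. Then
$$\varphi_n=\tilde\psi_n+(\tilde a-a)\operatorname{Re}z.$$
On the rescaled contact set, $\varphi_n=W_n/2$, and this set has asymptotically full measure in each bounded interval. Both $W_n$ and $\tilde\psi_n$ tend to zero locally in measure on $\mathbb R$, so $\tilde a=a$. Therefore
$$\varphi_n\to\pi\lambda'(x)|\operatorname{Im}z|$$
locally uniformly off $\mathbb R$. If $\lambda$ has a bounded density, (2.1) shows that the convergence is locally uniform on $\mathbb C$.

③ *The limit points.* Let $0<\eta<\rho(x)$. The pair provided by Proposition 4.1 satisfies the hypotheses of Proposition 3.2. Hence $(k_n)$ is locally bounded, and all weak limit points of bounded sequences in $\mathcal E_n$ lie in $PW_{\pi(\rho(x)+\eta)}$.

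For the pair provided by Proposition 4.2, inequality (4.1) with $y=\langle u\rangle^{-3}/n$ gives (3.3). By Proposition 3.3, $\Pi_nf\to f$ on $PW_{\pi(\rho(x)-\eta)}$.

The intersection over $\eta$ of the former spaces is $PW_{\pi\rho(x)}$, and the union of the latter is dense in it. Lemma 3.4 now yields
$$k_n\to S_{\rho(x)}\quad\text{locally uniformly on }\mathbb C^2. \tag{5.1}$$

④ *Conclusion.* Statement (i) follows from (2.3), (3.1), (5.1) and $W_n(0)=0$. The correlation functions are
$$\det[k_n(u_i,u_j)]\prod_ie^{-W_n(u_i)},$$
so they converge in $L^1_{\rm loc}$.

On each bounded interval, the compressions of $\Pi_n$ converge strongly and their traces converge. For positive operators this implies convergence in trace norm [21, Chapter 2]. The Laplace functionals of the processes are Fredholm determinants, so they converge too. This proves (ii).

For the addition, (2.3) and (5.1) show that (1.2) is locally uniform exactly when
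$$W_n(u)=n\big(V(x+u/n)-V(x)\big)-2au\to0$$
locally uniformly. This is equivalent to $V$ being differentiable at $x$ with $V'(x)=2a$. Finally, if $V'(x)$ exists, it must equal $2a$, because $W_n\to0$ locally in measure. ∎

## 6 Prescribed points: Lipschitz and convex potentials

*Proof of Theorem 1.3.* We use the pair $(\mu,0)$. Let $\varphi$ be the model potential whose Riesz measure $\nu$ is the limit in (b).

① *Convergence up to affine functions.* This step uses only (a) and (b). Set
$$\Gamma(z,t):=\log|z-t|-\log|i-t|+\frac{t\operatorname{Re}z}{1+t^2}.$$
The map $z\mapsto\Gamma(z,\cdot)$ is continuous from $\mathbb C$ to $L^2(\langle t\rangle^{5/2}dt)$, with norm $o(|z|^2)$ at infinity. By (a) and (b), $\rho_n$ converges weakly in $L^2(\langle t\rangle^{-5/2}dt)$ to the density of $\nu$. Thus
$$\int\Gamma(z,t)\rho_n(t)\,dt\to\int\Gamma(z,t)\,d\nu(t)$$
locally uniformly on $\mathbb C$.

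The left side differs from $\varphi_n$ by an affine function of $\operatorname{Re}z$. The right side differs from $\varphi$ by a harmonic function that is even in $\operatorname{Im}z$ and is $o(|z|^2)$. That function is also affine in $\operatorname{Re}z$. So there are real affine functions $\tilde\ell_n$ with
$$\varphi_n-\operatorname{Re}\tilde\ell_n\to\varphi\quad\text{locally uniformly on }\mathbb C. \tag{6.1}$$

② *Removing the affine functions.* By (b), there are points of the rescaled support of $\mu$ converging to $-1$ and to $-2$. At these points $\varphi_n=W_n/2\to0$ by (c), while $\varphi(-1)=\varphi(-2)=0$. Hence $\tilde\ell_n\to0$ and $\varphi_n\to\varphi$. Condition (c) also gives (3.1), so Proposition 3.2 applies.

③ *The other inclusion.* For $y=\langle u\rangle^{-3}$, (2.1) and (a) give
$$\varphi_n(u+iy)-\varphi_n(u)\lesssim\Big(\int\chi\Big(\frac{u-t}y\Big)^2\langle t\rangle^{5/2}dt\Big)^{1/2}\lesssim\big(y\langle u\rangle^{5/2}\big)^{1/2}\le1.$$
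Since $\varphi_n\le W_n/2$ on $\mathbb R$, condition (3.3) holds. Proposition 3.3, Lemma 3.4 and (2.3) complete the proof. ∎

*Proof of Corollary 1.4.* We use the standard translation argument for obstacle problems. For real $|t|\le1$ and $z\in\operatorname{supp}\mu$, (2.2) gives
$$h_\mu(z+t)\le V(z+t)/2\le h_\mu(z)+C|t|.$$
By Lemma 2.1, $h_\mu(z+t)\le h_\mu(z)+C|t|$ for all $z\in\mathbb C$. Thus $\operatorname{Re}C_\mu$ is bounded in the upper half-plane. The conjugate of a bounded harmonic function is the Poisson integral of a function in BMO [8, Chapter VI]. Hence $\mu=\rho\,dx$ with $\rho\in{\rm BMO}(\mathbb R)$.

Take $x_n=x$ and $r_n=1/n$. The hypothesis at $x$ gives (b) with $s=\rho(x)$. The functions $\rho_n$ have the same BMO norm and bounded averages over $[-1,1]$, which implies (a).

By (6.1), we can choose $\ell_n$ so that $\varphi_n\to\varphi$. The functions
$$W_n(u)-2\varphi_n(u)=n(V-2h_\mu)(x+u/n)$$
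are uniformly Lipschitz on bounded sets. They vanish on the rescaled support of $\mu$, which becomes dense by (b). So they tend to zero locally uniformly. Since $\varphi=0$ on $\mathbb R$, condition (c) follows. ∎

*Proof of Corollary 1.5.* For such $V$, the support of $\mu$ is an interval $[b_0,b]$, and on it
$$\rho(x)=\frac{\sqrt{(b-x)(x-b_0)}}{2\pi^2}\int_{b_0}^b\frac{V'(x)-V'(t)}{x-t}\,\frac{dt}{\sqrt{(b-t)(t-b_0)}};$$
see [20, Sections IV.1 and IV.3] or [11, Chapter 2].

Because $\alpha>\frac12$, the integral is continuous on $[b_0,b]$. It is positive at $b$: otherwise the monotone function $V'$ would be constant on $[b_0,b]$, forcing $\rho=0$. Hence $\rho(b-t)\sim\gamma\sqrt t$ and $\rho_n(u)\lesssim\sqrt{|u|}$. This gives (a) and (b).

Let $\ell_n$ be the tangent at $u=0$ to $\frac n2V(b+r_nu)$. Then $W_n=O(nr_n^{1+\alpha})\to0$ on bounded sets. Theorem 1.3 gives (1.3).

The function $U_n:=W_n-2\varphi_n$ is convex on $[0,\infty)$, with $U_n(0)=0$ and $U_n(1)\to\frac43$. Therefore $U_n(u)\ge u$ for $u\ge1$ and large $n$. By Lemma 3.1, the diagonal of (2.3) is $\lesssim\langle u\rangle^{2N}e^{-u}$ there.

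It follows that the traces of the compressions of $\Pi_n$ to $(t,\infty)$ converge, for each real $t$. As in Section 5, these compressions converge in trace norm. Thus
$$\mathbb P\big(\max_jx_j\le b+r_nt\big)\to\det(1-K_{\rm Ai})_{L^2(t,\infty)},$$
which is the Tracy–Widom distribution function. ∎

We close by showing that the exponent $\frac12$ cannot be included.

**6.1 Example.** Up to an additive constant, let
$$V(x)=2x^2+\max(x-1,0)^{3/2}.$$
This potential is convex and belongs to $C^{1,1/2}_{\rm loc}$. Its equilibrium measure is that of $2x^2$, the semicircle law on $[-1,1]$.

Rescale at $b=1$ as in Corollary 1.5. The functions $\varphi_n$ are the same as for $2x^2$, but now
$$W_n(u)\to W(u):=(\pi\gamma)^{-1}\max(u,0)^{3/2}.$$
Lemma 3.1 still applies, because $W_n=2\varphi_n$ on $[-1,0]$. So a subsequence of $(k_n)$ converges to an entire function $k$.

If (1.3) held, we would have $k(u,u)e^{-W(u)}=K_{\rm Ai}(u,u)$ on $\mathbb R$. The values for $u<0$ force $k(u,u)=K_{\rm Ai}(u,u)$ identically. This contradicts $W(u)>0$ and $K_{\rm Ai}(u,u)>0$ for $u>0$.

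## References

[1] R. J. Berman, Determinantal point processes and fermions on polarized complex manifolds: bulk universality, in *Algebraic and Analytic Microlocal Analysis*, Springer, 2018.

[2] P. Bourgade, L. Erdős, H.-T. Yau, Edge universality of beta ensembles, *Comm. Math. Phys.* 332 (2014).

[3] L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.

[4] P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, *Comm. Pure Appl. Math.* 52 (1999).

[5] P. D. Dragnev, E. B. Saff, Constrained energy problems with applications to orthogonal polynomials of a discrete variable, *J. Anal. Math.* 72 (1997).

[6] B. Eichinger, M. Lukić, B. Simanek, An approach to universality using Weyl $m$-functions, arXiv:2108.01629.

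[7] B. Eichinger, M. Lukić, H. Woracek, Necessary and sufficient conditions for universality limits, arXiv preprint, 2024.

[8] J. B. Garnett, *Bounded Analytic Functions*, Academic Press, 1981.

[9] Y. Kasahara, Spectral theory of generalized second order differential operators and its applications to Markov processes, *Japan. J. Math.* 1 (1975).

[10] M. Langer, R. Pruckner, H. Woracek, Canonical systems whose Weyl coefficients have dominating real part, arXiv preprint, 2021.

[11] E. Levin, D. S. Lubinsky, *Orthogonal Polynomials for Exponential Weights*, Springer, 2001.

[12] E. Levin, D. S. Lubinsky, Universality limits in the bulk for varying measures, *Adv. Math.* 219 (2008).

[13] E. Levin, D. S. Lubinsky, Universality limits at the soft edge of the spectrum via classical complex analysis, *Int. Math. Res. Not.* (2011).

[14] D. S. Lubinsky, Universality limits in the bulk for arbitrary measures on compact sets, *J. Anal. Math.* 106 (2008).

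[15] D. S. Lubinsky, An update on local universality limits for correlation functions generated by unitary ensembles, *SIGMA* 12 (2016), 078.

[16] A. Máté, P. Nevai, V. Totik, Szegő's extremum problem on the unit circle, *Ann. of Math.* 134 (1991).

[17] K. T.-R. McLaughlin, P. D. Miller, The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, *Int. Math. Res. Not.* (2008).

[18] L. Pastur, M. Shcherbina, Universality of the local eigenvalue statistics for a class of unitary invariant random matrix ensembles, *J. Stat. Phys.* 86 (1997).

[19] E. A. Rakhmanov, Equilibrium measure and the distribution of zeros of the extremal polynomials of a discrete variable, *Sb. Math.* 187 (1996).

[20] E. B. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[21] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

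[22] V. Totik, Asymptotics for Christoffel functions with varying weights, *Adv. in Appl. Math.* 25 (2000).
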